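\documentclass[10pt]{amsart}
\usepackage{amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\kk}{\Bbbk}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\id}{\mathrm{Id}}

\begin{document}

\title[Equidistribution of all subvarieties]{Equidistribution of all subvarieties for generic H\'enon maps of $\CC^{2m}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bedford and Smillie proved that the preimages of every algebraic curve under a H\'enon map of $\CC^2$ equidistribute towards the Green current. We extend this theorem to Zariski generic H\'enon maps of $\CC^{2m}$. The preimages of every algebraic set of pure codimension $s\leq m$ converge exponentially fast to a positive multiple of $T_+^s$, with no hypothesis at the indeterminacy set. We also determine the exact degree growth of every subvariety.
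\end{abstract}
\maketitle

\section{Introduction}
Let $f$ be a polynomial automorphism of $\CC^k$ of algebraic degree $d\geq 2$ and $I_\pm\subset\PP^k$ the indeterminacy sets of $f^{\pm1}$. Assume that $f$ is regular, that is, $I_+\cap I_-=\emptyset$, and write $\dim I_-=p-1$. If $\omega$ is the Fubini--Study form, then $d^{-n}(f^n)^*\omega$ tends to the Green current $T_+$, whose powers $T_+^s$ are well defined for $1\leq s\leq p$. These facts can be found in \cite{Sib}.
\smallskip

The known criterion for convergence towards $T_+^p$ is a regularity condition near $I_-$. It was indicated by Dinh--Sibony (\cite{DS09}) and established in detail by Ahn.

\begin{theorem}[See Theorem 1.3 in \cite{Ahn}]\label{thm:ahn}
Let $S$ be a positive closed $(p,p)$-current of unit mass on $\PP^k$ whose super-potential is bounded near $I_-$. Then $d^{-pn}(f^n)^*S$ converges to $T_+^p$.
\end{theorem}

Such a current has no Lelong numbers on $I_-$ (see Section 4 in \cite{Ahn}). So, for an algebraic set $V$, the hypothesis requires the closure $\overline V$ to miss $I_-$. This is impossible in codimension $s<p$. In dimension $2$, by contrast, no hypothesis is needed: by Bedford--Smillie (\cite{BS}), for \emph{every} algebraic curve $V$ the currents $d^{-n}[f^{-n}(V)]$ converge to a positive multiple of $T_+$.

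Our aim is to prove a theorem of this strength in higher dimension. From now on $k=2m$ with $m\geq 2$, and $f$ is a \emph{H\'enon map of $\CC^{2m}$}:
\begin{displaymath}
f(x,y)=(P(x)+Ay,\ x),\qquad x,y\in\CC^m.
\end{displaymath}
Here $A\in \mathrm{GL}_m(\CC)$, and $P$ is a polynomial self-map of $\CC^m$ of degree $d$ whose homogeneous part $H$ of degree $d$ vanishes only at $0$. These maps are regular with $p=m$. We call $(H,A)$ the \emph{leading part} of $f$ and denote by $\cH$ the irreducible variety of all leading parts.

\begin{theorem}\label{thm:main}
Let $1<\lambda<d$. There is a dense Zariski open set $\cH_\lambda\subset\cH$ such that the following holds whenever the leading part of $f$ lies in $\cH_\lambda$. For \emph{every} non-empty algebraic set $V\subset\CC^k$ of pure codimension $s$ with $1\leq s\leq m$, there is a rational number $c_V>0$ such that
\begin{displaymath}
d^{-sn}[f^{-n}(V)]\longrightarrow c_VT_+^s
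\end{displaymath}
as currents on $\PP^k$. Moreover, for each ball $\Omega\subset\CC^k$ there is $C>0$ such that
\begin{displaymath}
\big|\langle d^{-sn}[f^{-n}(V)]-c_VT_+^s,\varphi\rangle\big|\leq C\lambda^{-n}\|\varphi\|_{\cC^2}
\end{displaymath}
for all $n$ and all smooth test forms $\varphi$ supported in $\Omega$.
\end{theorem}

The set $V$ is chosen after $f$ and has arbitrary degree. The heart of the proof is to show that $f^{-1}$ eventually puts any such set in general position with respect to $I_-$. This holds in all codimensions.

\begin{theorem}\label{thm:degree}
Let $f$ be as in Theorem \ref{thm:main} and $V\subset\CC^k$ a non-empty algebraic set of pure codimension $s$ with $0<s<k$. For all large $n$, the closure of $f^{-n}(V)$ meets $I_-$ properly: the intersection has dimension $m-1-s$ if $s<m$ and is empty if $s\geq m$. There is a rational number $c_V>0$ such that, for all large $n$,
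\begin{displaymath}
\deg f^{-n}(V)=c_V\,d^{\,n\min\{s,\,k-s\}}.
\end{displaymath}
\end{theorem}

Both theorems also hold for $f^{-1}$, with the same set $\cH_\lambda$.

\begin{corollary}\label{cor}
Let $f$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item For any non-empty algebraic sets $V,W\subset\CC^k$ of pure dimension $m$, there is $c>0$ such that for all large $n$ the set $V\cap f^n(W)$ is finite and has exactly $c\,d^{mn}$ points, counted with multiplicity.
\item The map $f$ has no periodic subvariety of dimension $1,\dots,k-1$, and it preserves no non-trivial rational fibration.
\end{enumerate}
\end{corollary}

\begin{remark}
Genericity cannot be dropped. If $f$ is a product of plane H\'enon maps, a fiber of the projection to one factor has codimension $2$ and all its preimages have degree $1$. If $P=H$ and $A=\id$, then $\ell\times\ell$ is invariant for every line $\ell$ through $0$ with $H(\ell)=\ell$. Algebraicity cannot be dropped either: the Green current $T_-$ of $f^{-1}$ satisfies $f^*T_-^m=d^{-m}T_-^m$ on $\CC^k$. Regular automorphisms outside the above family are not treated in this paper.
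\end{remark}

The idea for Theorem \ref{thm:degree} is as follows. If it fails, then $V$ contains a point over a non-archimedean field whose whole backward orbit stays near $I_-$. Each backward step extracts a $d$-th root. Since $V$ is algebraic, it is invariant under the resulting Galois symmetries. A hypersurface whose multiplicity at two points is close to its degree is close to a cylinder over the line through them. For generic $A$, the lines produced at successive steps span $\CC^m$. This forces a suitable local degree of $f^{-n}(V)$ to decay exponentially, which is impossible for a positive integer. Once $V$ is in general position, we move it in a holomorphic family and combine Jensen's formula with a {\L}ojasiewicz type inequality.
\smallskip

We recall some related work. Convergence in bidegree $(1,1)$ for automorphisms was studied by Bedford--Smillie (\cite{BS}), Forn{\ae}ss--Sibony (\cite{FS}), Sibony (\cite{Sib}), Guedj--Sibony (\cite{GS}) and Dinh--Sibony (\cite{DS08}). Higher bidegrees appear in \cite{DS09} and \cite{Ahn}, under conditions near $I_-$. For generic \emph{endomorphisms} of $\PP^k$, all subvarieties equidistribute by \cite{DS09}. The Dinh--Sibony conjecture for arbitrary endomorphisms is proved in the recent preprint \cite{Exp}, which also estimates masses by moving the cycle in a holomorphic family. Endomorphisms have no indeterminacy, so the problem solved by Theorem \ref{thm:degree} does not arise for them. Our use of {\L}ojasiewicz inequalities for iterates follows \cite{DS10}, \cite{Taf} and \cite{Ahn}. Our use of valuations at infinity is in the spirit of Favre--Jonsson (\cite{FJ}).
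\medskip

Section \ref{sec:henon} collects basic properties of H\'enon maps, and Section \ref{sec:generic} introduces the generic conditions. Section \ref{sec:poly} contains an estimate for polynomials over a valued field. It is used in Section \ref{sec:orbits} to prove Theorem \ref{thm:degree} and Corollary \ref{cor}. Section \ref{sec:loja} gives the {\L}ojasiewicz type inequality, and Section \ref{sec:proof} completes the proof of Theorem \ref{thm:main}.

\subsection*{Notations}
\begin{itemize}
\item $L_\infty$: the hyperplane at infinity of $\PP^k$;
\item $\|\cdot\|$, $\dist$: the Euclidean norm and the Fubini--Study distance;
\item $\deg Z$: the sum of the degrees of the irreducible components of $Z$, with multiplicities if $Z$ is a cycle;
\item $g$: the endomorphism of $\PP^{m-1}$ induced by $H$. A vector $\zeta\neq0$ is \emph{critical} if $DH(\zeta)$ is singular, or equivalently if $[\zeta]$ is a critical point of $g$;
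\item $\lesssim$: an inequality up to a constant independent of $n$ and $\varphi$.
\end{itemize}

\section{H\'enon maps of $\CC^{2m}$}\label{sec:henon}
We have $f^{-1}(x,y)=(y,A^{-1}(x-P(y)))$. Exchanging $x$ and $y$ conjugates $f^{-1}$ to a H\'enon map with leading part $(-A^{-1}H,A^{-1})$. Inside $L_\infty$, we have $I_+=\{x=0\}$ and $I_-=\{y=0\}\simeq\PP^{m-1}$. On $L_\infty\setminus I_+$, the map $f$ is $[x:y:0]\mapsto[H(x):0:0]$. In particular, $f=g$ on $I_-$.

We use two standard consequences of B\'ezout's inequality (see \cite{Ful}). If $h$ is a polynomial map of degree at most $D$ and $\dim Z\leq l$, then $\deg\overline{h(Z)}\leq D^l\deg Z$. If $Z$ is an effective cycle of codimension $l$ in $\CC^k$, then
\begin{equation}\label{eq:bezout}
\deg f^{-n}(Z)\leq d^{ln}\deg Z.
\end{equation}

\begin{lemma}\label{lem:degree}
If $V$ has pure codimension $s$ and $\overline V$ meets $I_-$ properly, then $\deg f^{-1}(V)=d^{\min\{s,k-s\}}\deg V$.
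\end{lemma}
\begin{proof}
If $s\geq m$, then $f^{-1}$ is given on $\overline V$ by forms of degree $d$ without common zero, and it is injective on $V$. The formula follows.

If $s<m$, the points of $L_\infty\setminus I_+$ sent into $\overline V$ form a set of dimension $k-1-s$. A generic $s$-plane misses this set and $I_+$. Its image under $f$ has intersection number $d^s\deg V$ with $\overline V$, and all these intersections come from points of $\CC^k$.
\end{proof}

\begin{lemma}\label{lem:orbit}
Let $\Omega\subset\CC^k$ be a ball. Then $\|y\|\lesssim1+\|x\|^{1/d}$ on $\bigcup_{n\geq0}f^n(\Omega)$.
\end{lemma}
\begin{proof}
For large $C$, the set $\{\|y\|\geq\max(\|x\|,C)\}$ is mapped into itself by $f^{-1}$ and misses $\Omega$. So the forward orbit of $\Omega$ avoids it. If $(x,y)$ is in this orbit and $(x',y')=f(x,y)$, then $\|y'\|^d=\|x\|^d\lesssim1+\|x'\|$.
\end{proof}

Recall from \cite{Sib} that for $s\leq m$ the current $T_+^s$ has unit mass and no mass on $L_\infty$.

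\begin{lemma}\label{lem:smooth}
Let $1\leq s\leq m$ and let $\Theta$ be a smooth real closed $(s,s)$-form on $\PP^k$ cohomologous to $c\,\omega^s$. For $\varphi$ supported in a fixed ball $\Omega$,
\begin{displaymath}
|\langle d^{-sn}(f^n)^*\Theta-cT_+^s,\varphi\rangle|\lesssim d^{-n}\|\varphi\|_{\cC^2}.
\end{displaymath}
\end{lemma}
\begin{proof}
Let $u=\frac12\log(1+\|z\|^2)$. By Lemma \ref{lem:orbit}, $u\circ f-d\cdot u$ is bounded on the forward orbit of any ball. So $d^{-n}u\circ f^n$ converges to a potential of $T_+$, locally uniformly and with error $O(d^{-n})$. The Chern--Levine--Nirenberg inequality then gives the case $\Theta=c\,\omega^s$. It also shows that $(f^n)^*\omega^{s-1}$ has mass $O(d^{(s-1)n})$ on $\Omega$. In general, $\Theta=c\,\omega^s+dd^cU$ with $U$ smooth, and $\pm U$ is bounded by a multiple of $\omega^{s-1}$.
\end{proof}

\section{Generic leading parts}\label{sec:generic}
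We impose two conditions on $(H,A)$. They depend on positive integers $M$, $N$ and $L$.
\begin{itemize}
\item[(G1)] For every $a\in\PP^{m-1}$, the point $g^j(a)$ is critical for at most $M$ indices $0\leq j<N$.
\item[(G2)] There are no non-zero vectors $\zeta_0,\dots,\zeta_L$ and non-zero covectors $\xi_0,\dots,\xi_L$ such that, for all admissible $j$,
\begin{equation}\label{eq:chain}
g[\zeta_{j+1}]=[\zeta_j],\qquad \xi_j\wedge\big(\xi_{j+1}A^{-1}DH(\zeta_j)\big)=0,\qquad \xi_j(\zeta_j)=0.
\end{equation}
\end{itemize}
We call a solution of \eqref{eq:chain} a \emph{chain}. Each condition says that a projective variety depending algebraically on $(H,A)$ is empty. So both are Zariski open, and both persist over any algebraically closed field containing $\CC$.

Let $\zeta_0,\dots,\zeta_L$ be non-critical with $g[\zeta_{j+1}]=[\zeta_j]$, and set $S_j:=DH(\zeta_j)^{-1}A$. The middle relation in \eqref{eq:chain} then says that $\xi_{j+1}$ is proportional to $\xi_jS_j$. Hence the $\zeta_j$ belong to no chain exactly when the vectors
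\begin{equation}\label{eq:span}
\zeta_0,\quad S_0\zeta_1,\quad S_0S_1\zeta_2,\quad\dots,\quad S_0\cdots S_{L-1}\zeta_L
\end{equation}
span the whole space.

\begin{lemma}\label{lem:det}
Fix non-critical vectors $\zeta_0,\dots,\zeta_{m-1}$. The determinant of the first $m$ vectors in \eqref{eq:span} is a non-zero polynomial in $A$.
\end{lemma}
\begin{proof}
The exterior product of these vectors is
\begin{displaymath}
\zeta_0\wedge S_0\big(\zeta_1\wedge S_1(\zeta_2\wedge\cdots\wedge S_{m-2}\zeta_{m-1})\big),
\end{displaymath}
where the matrices act on exterior powers. Take a basis $(u_i)$ of vectors, a basis $(w_i)$ of covectors and $A=\sum_{i=1}^m\epsilon^iu_i\otimes w_i$. As $\epsilon\to0$, the leading term of $A$ on the $i$-th exterior power is $\epsilon^{1+\dots+i}(u_1\wedge\dots\wedge u_i)\otimes(w_1\wedge\dots\wedge w_i)$. So the coefficient of the lowest possible power of $\epsilon$ in our product is
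\begin{displaymath}
\Big(\prod_{i=1}^{m-1}\langle w_1\wedge\dots\wedge w_i,\,v_i\rangle\Big)v_m,\qquad
v_i:=\zeta_{m-i}\wedge DH(\zeta_{m-i})^{-1}(u_1\wedge\dots\wedge u_{i-1}).
\end{displaymath}
It is non-zero for generic $(u_i)$ and $(w_i)$.
\end{proof}

\begin{proposition}\label{prop:generic}
There are $M$ and $L$, depending only on $m$ and $d$, such that for every $N$ the conditions {\rm(G1)} and {\rm(G2)} hold on a dense Zariski open subset of $\cH$.
\end{proposition}
\begin{proof}
We need one example. Let $h$ be a rational map of $\PP^1$ of degree $d$ with no periodic critical point. An orbit visits each critical point at most once, so the local multiplicities of the iterates $h^n$ are uniformly bounded. Let $g$ be the symmetric product of $m-1$ copies of $h$. This is an endomorphism of $\PP^{m-1}$ of degree $d$, and it is the quotient of $(h,\dots,h)$ by a finite map. Hence the local multiplicities of $g^n$ are also uniformly bounded. Each passage through the critical set at least doubles the multiplicity. So $g$ has no periodic critical point, and there is $M$ such that (G1) holds for all $N$.

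Let $H$ be a lift of $g$. There are countably many periodic points. By Lemma \ref{lem:det}, we can choose $A$ so that no chain with $m$ terms lies over a periodic orbit.

Suppose that (G2) fails for $(H,A)$ for every $L$. By compactness, there is an infinite chain $b_j=([\zeta_j],[\xi_j])$, $j\geq0$. The Zariski closures of $\{b_j:j\geq i\}$ and of $\{(b_{j+1},b_j):j\geq i\}$ do not depend on $i$ for large $i$. Call them $Z$ and $\Gamma$. Both projections of $\Gamma$ equal $Z$, and the relations \eqref{eq:chain} hold on $Z$ and $\Gamma$. Therefore every point $([\zeta],[\xi])$ of $Z$ is the last term of arbitrarily long chains, lying over the forward orbit of $[\zeta]$.

The projection of $Z$ to $\PP^{m-1}$ is a non-empty algebraic set which $g$ maps onto itself. It contains a periodic point, since periodic points of a polarized endomorphism of a projective variety are Zariski dense (Theorem 5.1 in \cite{Fak}). This contradicts the choice of $A$.
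\end{proof}

We fix $M$ and $L$ from now on. Section \ref{sec:orbits} provides an integer $N_0=N_0(m,d)>mM$. We choose $N\geq N_0$ so large that
\begin{equation}\label{eq:delta}
\delta:=d^{mM/N}\quad\textrm{satisfies}\quad\delta^2<d/\lambda.
\end{equation}

\begin{definition}
The set $\cH_\lambda$ consists of the pairs $(H,A)$ such that both $(H,A)$ and $(-A^{-1}H,A^{-1})$ satisfy (G1) and (G2).
\end{definition}

It is dense and Zariski open. In the rest of the paper, the leading part of $f$ lies in $\cH_\lambda$.

\section{Polynomials over a non-archimedean field}\label{sec:poly}
Let $\KK$ be a complete algebraically closed field with a non-trivial non-archimedean absolute value. We assume that $\KK$ contains a trivially valued subfield $\kk\supset\CC$ which maps onto the residue field. We use the maximum norm $|\cdot|$ on $\KK^m$, and $B(y,\rho)$ denotes a closed ball. The \emph{direction} of a vector $\eta\neq0$ is the reduction in $\kk^m$ of a multiple of $\eta$ of norm $1$.

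For a non-zero polynomial $Q$, set $|Q|_B:=\sup_B|Q|$. If $Q(y+z)=\sum c_\mu z^\mu$, then
\begin{equation}\label{eq:gauss}
|Q|_{B(y,\rho)}=\max_\mu|c_\mu|\rho^{|\mu|}.
\end{equation}
This norm is multiplicative. The function $\phi(r):=\log|Q|_{B(y,e^r)}$ is convex and piecewise affine, with slopes in $[0,\deg Q]$.

\begin{lemma}\label{lem:two}
For a polynomial $q$ in one variable and $\Delta>0$,
\begin{displaymath}
|q|_{B(0,1)}^3\leq|q|_{B(0,e^\Delta)}\,|q|_{B(0,e^{-\Delta})}\,|q|_{B(1,e^{-\Delta})}.
\end{displaymath}
\end{lemma}
\begin{proof}
By multiplicativity, we may assume $q(z)=z-a$. If $|a|>1$, the left side is $|a|^3$ and each factor on the right is at least $|a|$. If $|a|\leq1$, the left side is $1$, and we use $\max(|a|,|a-1|)=1$.
\end{proof}

The next lemma says that if $Q$ is as small near $m$ independent translates of $y$ as it is near $y$, then the slope of $\phi$ drops by a definite factor.

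\begin{lemma}\label{lem:slope}
Let $r'<r''$ and $\Delta>0$. Let $\sigma'$ and $\sigma''$ be the right derivatives of $\phi$ at $r'$ and $r''$. Suppose that there are vectors $\eta_1,\dots,\eta_m$ with linearly independent directions such that $\rho_j:=\log|\eta_j|$ lies in $[r'+\Delta,r''-\Delta]$ and
\begin{displaymath}
\log|Q|_{B(y+\eta_j,\,e^{\rho_j-\Delta})}\leq\phi(\rho_j-\Delta)
\end{displaymath}
for every $j$. Then
\begin{displaymath}
\sigma'\leq m\Big(1+3\,\frac{r''-r'}{\Delta}\Big)(\sigma''-\sigma').
\end{displaymath}
\end{lemma}
\begin{proof}
After an affine isometry, $y=0$ and $\eta_j$ lies on the $j$-th coordinate axis. By \eqref{eq:gauss}, there is $\mu$ with $|\mu|=\sigma'$ and $\log|c_\mu|+\sigma'r'=\phi(r')$. Renumber the coordinates so that $\mu_1\geq\sigma'/m$. Write $\rho=\rho_1$, $\eta_1=(b,0,\dots,0)$ and $\beta=(\mu_2,\dots,\mu_m)$.

Let $q(z_1)$ be the coefficient of $z_2^{\mu_2}\cdots z_m^{\mu_m}$ in $Q(bz)$. On the one hand,
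\begin{displaymath}
\log|q|_{B(0,1)}\geq\log|c_\mu|+\sigma'\rho\geq\phi(\rho)-(\sigma''-\sigma')(r''-r').
\end{displaymath}
On the other hand, \eqref{eq:gauss} gives $\log|q|_{B(0,e^r)}\leq\phi(\rho+r)-|\beta|r$ for all $r$. By hypothesis, the bound for $r=-\Delta$ also holds on $B(1,e^{-\Delta})$. Lemma \ref{lem:two} yields
\begin{align*}
3\log|q|_{B(0,1)}&\leq\phi(\rho+\Delta)+2\phi(\rho-\Delta)+|\beta|\Delta\\
&\leq3\phi(\rho)+(\sigma''-2\sigma'+|\beta|)\Delta.
\end{align*}
We compare the two estimates and use $|\beta|\leq\sigma'-\sigma'/m$.
\end{proof}

\section{Backward orbits at infinity}\label{sec:orbits}
We keep the fields $\kk\subset\KK$ and set $R_j:=\exp(d^{-j})$, so that $R_j=R_{j+1}^d$. Theorem \ref{thm:degree} will follow from the next transcendence statement.

\begin{theorem}\label{thm:trans}
Let $(x_j)_{j\geq0}$ be a sequence in $\KK^m$ such that
\begin{equation}\label{eq:rec}
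x_j=P(x_{j+1})+Ax_{j+2}\quad\textrm{and}\quad|x_j|=R_j\qquad\textrm{for all }j.
\end{equation}
Then the coordinates of $(x_0,x_1)$ generate a field of transcendence degree at least $m+1$ over $\kk$.
\end{theorem}

The recurrence means that $f^{-j}(x_0,x_1)=(x_j,x_{j+1})$. We argue by contradiction and assume that the transcendence degree is at most $m$.

\subsection{Local degrees}
Let $t_0$ be a coordinate of $x_0$ with $|t_0|=R_0$, and choose $t_j\in\KK$ with $t_{j+1}^d=t_j$. The complete fields $F_j:=\kk((1/t_j))\subset\KK$ form an increasing sequence. Let $\zeta_j\in\kk^m\setminus\{0\}$ be the reduction of $x_j/t_j$. Then $H(\zeta_{j+1})=\zeta_j$. By (G1), at most $M$ among any $N$ consecutive vectors $\zeta_j$ are critical.

Set $B_j:=B(x_j,R_j^{-d})$. On $B_{j+1}$, the map $P$ has Lipschitz constant at most $R_{j+1}^{d-1}$. Since $R_{j+1}^{-1}=R_{j+2}^{-d}$, we get
\begin{equation}\label{eq:boxes}
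f^{-1}(B_j\times B_{j+1})\subset B_{j+1}\times B_{j+2}.
\end{equation}

\begin{definition}
Let $\chi(j)$ be the least degree of an algebraic subset of $\KK^{2m}$ which is defined over $F_j$, has dimension at most $m-1$, and meets $B_j\times B_{j+1}$.
\end{definition}

As $t_0$ is transcendental over $\kk$, the Zariski closure of $(x_0,x_1)$ over $\kk(t_0)$ has dimension at most $m-1$. So $\chi(0)$ is finite. By \eqref{eq:boxes} and B\'ezout's inequality,
\begin{equation}\label{eq:crude}
1\leq\chi(j+1)\leq d^m\chi(j).
\end{equation}
We will show that $\chi(j)\to0$.

\begin{lemma}\label{lem:gap}
Let $c_*:=d^{-mM}$. For all large $j$, we have $|x_j/t_j-\zeta_j|\leq R_j^{-c_*}$.
\end{lemma}
\begin{proof}
Write $|x_j/t_j-\zeta_j|=R_j^{-c_j}$ with $0<c_j\leq\infty$. By \eqref{eq:rec},
\begin{displaymath}
|H(x_{j+1}/t_{j+1})-H(\zeta_{j+1})|\leq\max(R_j^{-c_j},R_{j+1}^{-1}).
\end{displaymath}
Let $\kappa$ be the local multiplicity of $H$ at $\zeta_{j+1}$. In the local ring at that point, the components of $H-H(\zeta_{j+1})$ generate an ideal containing the $\kappa$-th power of the maximal ideal. So the left side is at least $|x_{j+1}/t_{j+1}-\zeta_{j+1}|^\kappa$. Thus $c_{j+1}\geq\min(dc_j,1)/\kappa$.

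We always have $\kappa\leq d^m$, and $\kappa=1$ at non-critical points. Hence $c_{j+N}\geq d^{-mM}\min(d^Nc_j,1)\geq\min(dc_j,c_*)$, because $N>mM$. The lemma follows.
\end{proof}

\subsection{Non-critical segments}
In this subsection, we fix $n\leq n'$ such that the bound of Lemma \ref{lem:gap} holds at $n$ and $\zeta_j$ is non-critical for $n<j\leq n'$. Put $J:=mM+2$ and $S_j:=DH(\zeta_j)^{-1}A$. We first show that, along such a segment, $x_j$ is almost an affine function of $x_{j+1}$.

\begin{lemma}\label{lem:affine}
For $n<j\leq n'$, there are affine maps $\alpha_j(w)=p_j+\Lambda_jw$ with coefficients in $F_j$ such that
\begin{enumerate}
\item $|p_j-t_j\zeta_j|<R_j$;
\item the entries of $t_j^{d-1}\Lambda_j+S_j$ have absolute value less than $1$, and so $\alpha_j$ multiplies all distances by $R_j^{1-d}$;
\item $\alpha_j(B_{j+1})=B_j$ if $j\geq n+J$.
\end{enumerate}
\end{lemma}
\begin{proof}
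Start with the constant map $\alpha_n\equiv t_n\zeta_n$. Given $\alpha_{j-1}$, set $\widetilde P:=P-\alpha_{j-1}$. The map $x\mapsto t_j^{-d}\widetilde P(t_jx)$ has coefficients in the valuation ring of $F_j$ and reduces to $H-\zeta_{j-1}$. By Hensel's lemma, $\widetilde P$ has a zero $p_j\in F_j^m$ satisfying (1). Define $\Lambda_j:=-D\widetilde P(p_j)^{-1}A$. Then (2) holds.

Let $\epsilon_j:=|x_j-\alpha_j(x_{j+1})|$ and $h:=x_j-p_j$, so that $|h|<R_j$. By \eqref{eq:rec} and Taylor's formula,
\begin{displaymath}
|\widetilde P(x_j)+Ax_{j+1}|=\epsilon_{j-1},\qquad|\widetilde P(x_j)-D\widetilde P(p_j)h|\leq R_j^{d-2}|h|^2.
\end{displaymath}
It follows first that $|h|\leq R_j^{1-d}\max(\epsilon_{j-1},R_{j+1})$, and then that
\begin{displaymath}
\epsilon_j\leq\max\big(R_j^{1-d}\epsilon_{j-1},\,|h|^2/R_j\big)\leq\max\big(R_j^{1-d}\epsilon_{j-1},\,R_j^{1-2d+2/d}\big).
\end{displaymath}
Since $1-2d+2/d\leq-d$, we obtain $\epsilon_j/R_j\leq\max(\epsilon_{j-1}/R_{j-1},R_j^{-d-1})$. By induction, $\epsilon_j/R_j\leq\max(R_n^{-c_*},R_j^{-d-1})$. For $j\geq n+J$ we have $c_*d^{j-n}\geq d+1$. Hence $\epsilon_j\leq R_j^{-d}$, and (3) follows from (2).
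\end{proof}

\begin{proposition}\label{prop:decay}
There are $C_0\geq1$ and $0<\theta<1$, depending only on $m$ and $d$, such that $\chi(n')\leq C_0\theta^{n'-n}\chi(n)$.
\end{proposition}
\begin{proof}
Put $a:=n+J$. By \eqref{eq:crude}, we may assume $n'>a$. Take a set realizing $\chi(n)$, apply $f^{-J}$ and project to the first factor $\KK^m$. The closure of the image is a proper algebraic subset defined over $F_n$, and it meets $B_a$. So there are a non-zero polynomial $Q$ over $F_n$ and a point $y$ with
\begin{displaymath}
\deg Q\leq d^{mJ}\chi(n),\qquad y\in B_a,\qquad Q(y)=0.
\end{displaymath}
Let $\phi(r):=\log|Q|_{B(y,e^r)}$. For $a\leq j\leq n'$, define
\begin{displaymath}
\beta_j:=\alpha_a\circ\dots\circ\alpha_j,\qquad y_j:=\beta_j(0)\in F_j^m,\qquad r_j:=\log(R_jR_{j+1}R_a^{-d}).
\end{displaymath}
The map $\beta_j$ multiplies distances by $R_jR_a^{-d}$ and sends $B_{j+1}$ onto $B_a$. In particular, $|y-y_j|\leq e^{r_j}$. Let $\sigma_j$ be the right derivative of $\phi$ at $r_j$. This sequence is non-increasing, and $\sigma_a\leq\deg Q$.
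\smallskip

\noindent{\it Step 1: the slopes decay.} Let $a\leq j<n'$. Let $\gamma$ be the isometric automorphism of $F_{j+1}$ over $F_j$ given by $t_{j+1}\mapsto e^{2\pi\sqrt{-1}/d}t_{j+1}$. Set
\begin{displaymath}
\eta_j:=\gamma(y_{j+1})-y_{j+1}=\Lambda_a\cdots\Lambda_j\big(\gamma(p_{j+1})-p_{j+1}\big).
\end{displaymath}
By Lemma \ref{lem:affine}, this vector has norm $e^{r_j}$ and direction $S_a\cdots S_j\zeta_{j+1}$. Since $\gamma$ fixes the coefficients of $Q$, it sends the Taylor coefficients of $Q$ at $y_{j+1}$ to those at $\gamma(y_{j+1})$. By \eqref{eq:gauss},
\begin{equation}\label{eq:galois}
\log|Q|_{B(y+\eta_j,e^r)}=\phi(r)\qquad\textrm{for all }r\geq r_{j+1}.
\end{equation}

Now let $i\geq a$ with $i+L+2\leq n'$. Apply (G2), in the form \eqref{eq:span}, to $\zeta_{i+2},\dots,\zeta_{i+L+2}$. It shows that $m$ of the vectors $\eta_{i+1},\dots,\eta_{i+L+1}$ have linearly independent directions. Take
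\begin{displaymath}
r'=r_{i+L+2},\qquad r''=r_i,\qquad\Delta=r_{i+L+1}-r_{i+L+2}.
\end{displaymath}
The gaps $r_j-r_{j+1}$ decrease geometrically with ratio $1/d$. So $r''-r'\leq2d^{L+1}\Delta$, and \eqref{eq:galois} gives the hypothesis of Lemma \ref{lem:slope}. With $C_1:=m(1+6d^{L+1})$, that lemma gives $\sigma_{i+L+2}\leq\frac{C_1}{C_1+1}\,\sigma_i$. Therefore
\begin{equation}\label{eq:sigma}
\sigma:=\sigma_{n'-1}\leq C_2\theta^{n'-n}\chi(n),
\end{equation}
where $C_2$ and $\theta<1$ depend only on $m$ and $d$.
\smallskip

\noindent{\it Step 2: from slopes to degrees.} Write $R=R_{n'}$ and $B=B_{n'+1}$. The ball $B$ has radius $1/R$ and lies in $B(0,R^{1/d})$. The polynomial $\widetilde Q:=Q\circ\beta_{n'}$ is defined over $F_{n'}$ and vanishes at $w_0:=\beta_{n'}^{-1}(y)\in B$. The image of $B(0,R)$ under $\beta_{n'}$ is a ball around $y$ of radius at most $e^{r_{n'-1}}$. Hence
\begin{displaymath}
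|\widetilde Q|_{B(0,R)}\leq R^{2\sigma}|\widetilde Q|_B.
\end{displaymath}
Let $Q'$ be the sum of the monomials of $\widetilde Q$ of degree at most $4\sigma$. A monomial of degree $l>4\sigma$ is bounded on $B$ by $R^{-l/2}|\widetilde Q|_{B(0,R)}<|\widetilde Q|_B$. Thus
\begin{displaymath}
|Q'(w_0)|<|\widetilde Q|_B=|Q'|_B.
\end{displaymath}
A polynomial without zeros on a ball has constant absolute value there, as one sees by factoring it on lines. So $Q'$ has a zero in $B$.

The set $\{(\alpha_{n'}(w),w):Q'(w)=0\}$ is defined over $F_{n'}$, has dimension $m-1$ and meets $B_{n'}\times B_{n'+1}$. Hence $\chi(n')\leq4\sigma$, and we conclude by \eqref{eq:sigma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
Let $n$ be large. The indices in $(n,n+N]$ split into at most $M$ critical ones and at most $M+1$ non-critical segments. By \eqref{eq:crude} and Proposition \ref{prop:decay},
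\begin{displaymath}
\chi(n+N)\leq d^{mM}C_0^{M+1}\theta^{N-M}\chi(n).
\end{displaymath}
The constants $M$, $C_0$ and $\theta$ do not depend on $N$. We take for $N_0>mM$ an integer such that the factor on the right is at most $1/2$ whenever $N\geq N_0$. Then $\chi(n)\to0$, which contradicts $\chi\geq1$.
\end{proof}

\subsection{Degrees of subvarieties}
\begin{proof}[Proof of Theorem \ref{thm:degree}]
By Lemma \ref{lem:degree}, it suffices to prove the first assertion. We may assume that $V$ is irreducible. Let $\nu:=\max(\dim V-m,0)$. Suppose that, for infinitely many $n$, the set $\overline{f^{-n}(V)}\cap I_-$ has an irreducible component $Z_n$ of dimension at least $\nu$.

Write $f^{-j}=(x_j,x_{j+1})$ and regard the $x_j$ as vectors of regular functions on $V$. Choose a divisorial valuation of $\CC(f^{-n}(V))=\CC(V)$ with center $Z_n$. The associated absolute value $|\cdot|_n$ is trivial on $\CC$ and satisfies $|x_n|_n>\max(1,|x_{n+1}|_n)$. By descending induction, $|x_{j-1}|_n=|x_j|_n^d$ for $1\leq j\leq n$. We normalize it so that $|x_j|_n=R_j$ for $j\leq n$.

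The reduction of $[x_0]$ is the generic point of $g^n(Z_n)$, which has dimension at least $\nu$. After passing to a subsequence, we find a fixed coordinate $t$ of $x_0$ with $|t|_n=R_0$, and fixed coordinates $u_1,\dots,u_\nu$ of $x_0/t$ whose reductions are algebraically independent over $\CC$. So $|\cdot|_n$ is trivial on $\CC[u_1,\dots,u_\nu]$.

The absolute values $|\cdot|_n$ are pointwise bounded on the ring $\CC[V][1/t]$. By Tychonoff's theorem, they have a cluster point $|\cdot|$. It is a multiplicative ultrametric seminorm, it is trivial on $\CC[u_1,\dots,u_\nu]$, and $|x_j|=R_j$ for all $j$. Divide the ring by the kernel of $|\cdot|$, and let $\KK$ be the completed algebraic closure of the fraction field.

Let $\kk$ be a maximal trivially valued subfield of $\KK$ containing $\CC(u_1,\dots,u_\nu)$. By maximality, $\kk$ is algebraically closed and maps onto the residue field. The images of the $x_j$ in $\KK^m$ satisfy \eqref{eq:rec}. But $(x_0,x_1)$ has transcendence degree at most $\dim V-\nu\leq m$ over $\kk$. This contradicts Theorem \ref{thm:trans}.
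\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) For large $a$, the closure of $f^{-a+1}(V)$ misses $I_-$. So the points at infinity of $f^{-a}(V)$ lie in $I_+$. By Theorem \ref{thm:degree} for $f^{-1}$, the closure of $f^b(W)$ misses $I_+$ for large $b$. The two closures then meet only in $\CC^k$, hence in a finite set. B\'ezout's theorem gives $\deg f^{-a}(V)\cdot\deg f^b(W)=c\,d^{m(a+b)}$ points. Finally, apply $f^a$.

(2) The preimages of a periodic subvariety have bounded degree. So do those of a component of a very general fiber of an invariant fibration. Theorem \ref{thm:degree} excludes both.
\end{proof}

\section{{\L}ojasiewicz type inequalities}\label{sec:loja}
We return to complex analysis. The constant $\delta>1$ is the one in \eqref{eq:delta}.

\begin{lemma}\label{lem:holder}
Let $U\subset\CC^{m-1}$ be an open set of diameter at most $1$ and $u_0\in U$. Let $F$ be a proper holomorphic map of degree at most $\kappa$ from $U$ onto the ball of radius $\epsilon$ centered at $F(u_0)$ in $\CC^{m-1}$. Then every point $b$ of this ball has a preimage $u$ with
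\begin{displaymath}
\|u-u_0\|\leq C_m\big(\|b-F(u_0)\|/\epsilon\big)^{1/\kappa},
\end{displaymath}
where $C_m$ depends only on $m$.
\end{lemma}
\begin{proof}
For a unit covector $\xi$, the product $\prod_{F(u)=b}\xi(u-u_0)$ is holomorphic in $b$, bounded by $1$ and zero at $F(u_0)$. By the Schwarz lemma, its modulus is at most $\|b-F(u_0)\|/\epsilon$. Take logarithms and average over $\xi$. The average of $\log|\xi(v)|$ is $\log\|v\|-\log C_m$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:components}
Let $\pi$ be a finite holomorphic self-map of $\PP^{m-1}$ and $r_0>0$. There is $C>0$ with the following property. If $0\leq l\leq n$ and $D$ is a ball of radius $\exp(-C\delta^n)$, then every component of $(\pi\circ g^l)^{-1}(D)$ has diameter less than $r_0$ and covers $D$ with degree at most $C\delta^n$.
\end{lemma}
\begin{proof}
Let $G$ be a finite self-map of $\PP^{m-1}$ with local multiplicities at most $\kappa$. By compactness, after decreasing $r_0$, the components of the preimage of any ball of radius $r_0$ lie in small charts and have degree at most $\kappa$. Let $r<r_0$. By Lemma \ref{lem:holder}, the preimage of a set of diameter $r$ lies within distance $O(r^{1/\kappa})$ of a single fiber of $G$. So its components have diameter $O(r^{1/\kappa})$.

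By (G1), this applies to $G=g^N$ with $\kappa=d^{mM}=\delta^N$. Write $\pi\circ g^l$ as $(\pi\circ g^i)\circ(g^N)^j$ with $0\leq i<N$, and pull back $D$ one factor at a time. All the components that appear have diameter $O(\exp(-C\delta^n/(\kappa'\kappa^j)))$, where $\kappa'$ bounds the multiplicities of the $N$ maps $\pi\circ g^i$. Since $\kappa^j\leq\delta^n$, these diameters stay below $r_0$ for large $C$. The total degree is at most $\kappa'\kappa^j$.
\end{proof}

Let $1\leq s\leq m$, and let $X\subset\PP^k$ be an algebraic set of pure codimension $s$ which meets $I_-$ properly. We can choose forms $Q_1,\dots,Q_m$ of the same degree, without common zero on $I_-$, such that $Q_1,\dots,Q_s$ vanish on $X$. Then
\begin{displaymath}
Y:=\{Q_1=\dots=Q_s=0\}\supset X
\end{displaymath}
meets $I_-$ properly and has pure codimension $s$. The map $\pi:=[Q_1:\dots:Q_m]$ is holomorphic near $I_-$ and finite on $I_-$. Let $Y_n:=f^{-n}(Y\cap\CC^k)$.

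\begin{proposition}\label{prop:loja}
For every ball $\Omega\subset\CC^k$, there is $C>0$ such that the following holds for $n\geq1$. If $z\in\Omega$ and $\dist(f^n(z),Y)\leq r\leq\exp(-Cn\delta^{2n})$, then $z$ is within Euclidean distance $r^{1/(C\delta^n)}$ of $Y_n$.
\end{proposition}
\begin{proof}
Let $C_1$ be the constant of Lemma \ref{lem:components} for $\pi|_{I_-}$ and a small $r_0$. Put $\epsilon:=\exp(-C_1\delta^n)$ and $R:=\exp(C_2\delta^n)$ with $C_2\gg C_1$. Write $z_i:=f^i(z)$. Let $j$ be the first index less than $n$ with $\|z_j\|\geq R$, and let $j=n$ if there is none. Then $\|z_i\|\lesssim R^d$ for $i\leq j$.

We claim that there is $w\in Y_{n-j}$ with
\begin{equation}\label{eq:claim}
\|w-z_j\|\lesssim R^{2d}\,r^{1/(C_1\delta^n)}.
\end{equation}
This suffices. Indeed, $f^{-1}$ has Lipschitz constant $O(R^{d^2})$ on the unit balls around $z_1,\dots,z_j$. So applying $f^{-j}$ multiplies the distance by at most $\exp(O(n\delta^n))$. For large $C$, all these factors are absorbed by $r^{1/(2C_1\delta^n)}$.

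If $j=n$, then \eqref{eq:claim} follows by comparing the two metrics near $z_n$. Assume that $l:=n-j>0$. By Lemma \ref{lem:orbit}, the point $z_j=(x,y)$ is within distance $O(R^{-1/2})$ of $I_-$. Divide by the largest coordinate of $x$ to get affine coordinates $(u,v)\in\CC^{m-1}\times\CC^{m+1}$ on $\PP^k$ with $I_-=\{v=0\}$. Then $z_j=(u_0,v_0)$, where $u_0$ is bounded and $\|v_0\|\lesssim R^{-1/2}$. For $\|u-u_0\|\leq1$, consider
\begin{displaymath}
F_0(u):=\pi(f^l(u,0))=\pi(g^l(u)),\qquad F(u):=\pi(f^l(u,v_0)).
\end{displaymath}
The maps $f$ and $\pi$ are Lipschitz near $I_-$, and $n\lesssim\delta^n$. So, for large $C_2$, the first $l$ iterates of $(u,v_0)$ stay near $I_-$, the map $F$ is well defined, and $\dist(F,F_0)\leq\epsilon/10$.

Let $D$ be the ball of radius $\epsilon$ around $F_0(u_0)$, and $U$ the component of $F_0^{-1}(D)$ containing $u_0$. By Lemma \ref{lem:components}, the set $U$ is small and $F_0:U\to D$ is proper of degree at most $C_1\delta^n$. Let $D'$ be the ball of radius $\epsilon/2$ around $F(u_0)$. By Rouch\'e's theorem, $F:U\cap F^{-1}(D')\to D'$ is proper of the same degree.

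The point $F(u_0)=\pi(z_n)$ is within distance $O(r)$ of a point $b$ whose first $s$ homogeneous coordinates vanish. Lemma \ref{lem:holder} gives $u$ with $F(u)=b$ and $\|u-u_0\|\lesssim(r/\epsilon)^{1/(C_1\delta^n)}\lesssim r^{1/(C_1\delta^n)}$. The point $w=(u,v_0)$ lies in $Y_l$, and $\|w-z_j\|\leq\|z_j\|\,\|u-u_0\|$ in $\CC^k$. This proves \eqref{eq:claim}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
By Theorem \ref{thm:degree}, we may replace $V$ by one of its preimages and assume that $X:=\overline V$ meets $I_-$ properly and that $\deg f^{-n}(V)=d^{sn}\deg V$ for all $n$. Then $c_V=\deg V$. Let $q:=k-s$. Fix a ball $\Omega\subset\CC^k$ and a smooth $(q,q)$-form $\varphi$ supported in $\Omega$ with $\|\varphi\|_{\cC^2}\leq1$.

For a $(k+1)\times(k+1)$ matrix $b$ of norm less than $1$, let $\tau_b$ be the automorphism of $\PP^k$ induced by $\id+b$. For $\|b\|<1/2$ and $t\in\CC$ with $|t|<2$, define
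\begin{displaymath}
\psi_{n,b}(t):=\big\langle(\tau_{tb})_*[X],\,(f^n)_*\varphi\big\rangle.
\end{displaymath}
The form $(f^n)_*\varphi$ is smooth with compact support in $\CC^k$, so $\psi_{n,b}$ is smooth. Its value at $0$ is $\langle[f^{-n}(V)],\varphi\rangle$.

\begin{proposition}\label{prop:jensen}
Uniformly in $b$, we have for $n\geq1$
\begin{displaymath}
\Big|\psi_{n,b}(0)-\frac1{2\pi}\int_{|t|=1}\psi_{n,b}(t)\,|dt|\Big|\lesssim n\,\delta^{2n}d^{(s-1)n}.
\end{displaymath}
\end{proposition}
\begin{proof}
Consider the rational map $h_n(t,x):=f^{-n}(\tau_{tb}(x))$ from $\CC\times X$ to $\CC^k$. Let $W_n:=(h_n)_*[\CC\times X]$. This is an effective algebraic cycle of dimension $q+1$ in $\CC^k$, possibly zero. The map $h_0$ has degree at most $1$ in each variable, so $\deg W_0\leq(q+1)\deg X$. Since $W_n=f^{-n}(W_0)$ has codimension $s-1$, inequality \eqref{eq:bezout} gives
\begin{equation}\label{eq:Wn}
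\deg W_n\lesssim d^{(s-1)n}.
\end{equation}

The function $\psi_{n,b}$ is the integral of $h_n^*\varphi$ along $X$. So $dd^c\psi_{n,b}$ is the integral of $h_n^*(dd^c\varphi)$ along $X$. If $|t|\leq r\leq1$ and $h_n(t,x)\in\Omega$, then $h_n(t,x)$ lies in
\begin{displaymath}
\Omega_r:=\{z\in\Omega:\dist(f^n(z),X)\leq C_1r\},
\end{displaymath}
where $C_1$ is a fixed constant. Let $\mathfrak m(r)$ be the Euclidean mass of $W_n$ on $\Omega_r$. By Jensen's formula, the quantity to be estimated is
\begin{displaymath}
\lesssim\int_0^1\Big|\int_{|t|<r}dd^c\psi_{n,b}\Big|\,\frac{dr}r\lesssim\int_0^1\mathfrak m(r)\,\frac{dr}r.
\end{displaymath}

We use Lelong's volume estimates (see \cite{Dem}). An effective algebraic cycle $Z$ of dimension $l$ has mass $O(\rho^{2l}\deg Z)$ in any ball of radius $\rho$. Its mass there is at least a constant times $\rho^{2l}$ if the center lies on $Z$. In particular, \eqref{eq:Wn} gives $\mathfrak m(r)\lesssim d^{(s-1)n}$ for all $r$.

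Now let $r\leq r_n:=\exp(-C_3n\delta^{2n})$ and $\rho:=r^{1/(C_2\delta^n)}$, where $C_3\gg C_2\gg1$. By Proposition \ref{prop:loja}, the set $\Omega_r$ lies in the $\rho$-neighborhood of $Y_n$. The set $Y_n$ has pure dimension $q$ and degree $O(d^{sn})$. Using a maximal $\rho$-separated subset of the part of $Y_n$ near $\Omega$, we cover $\Omega_r$ by $O(d^{sn}\rho^{-2q})$ balls of radius $3\rho$. Therefore
\begin{displaymath}
\mathfrak m(r)\lesssim d^{sn}\rho^{-2q}\cdot d^{(s-1)n}\rho^{2q+2}\leq\rho,
\end{displaymath}
because $\rho\leq d^{-2sn}$ when $C_3/C_2$ is large. Altogether,
\begin{displaymath}
\int_0^1\mathfrak m(r)\,\frac{dr}r\lesssim\int_0^{r_n}r^{1/(C_2\delta^n)}\,\frac{dr}r+d^{(s-1)n}\log\frac1{r_n}\lesssim n\,\delta^{2n}d^{(s-1)n}.\qedhere
\end{displaymath}
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Let $\varrho$ be a smooth probability measure with compact support in $\{\|b\|<1/2\}$, invariant under multiplication by scalars of modulus $1$. The current
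\begin{displaymath}
\Theta:=\int(\tau_b)_*[X]\,d\varrho(b)
\end{displaymath}
is a smooth closed form cohomologous to $c_V\omega^s$ (see Section 2.1 in \cite{DS09}). For $|t|=1$, the average of $\psi_{n,b}(t)$ with respect to $\varrho$ equals $\langle(f^n)^*\Theta,\varphi\rangle$. Proposition \ref{prop:jensen}, Lemma \ref{lem:smooth} and \eqref{eq:delta} now give
\begin{displaymath}
\big|\langle d^{-sn}[f^{-n}(V)]-c_VT_+^s,\varphi\rangle\big|\lesssim n(\delta^2/d)^n+d^{-n}\lesssim\lambda^{-n}.
\end{displaymath}

Finally, the currents $d^{-sn}[f^{-n}(V)]$ all have mass $c_V$ on $\PP^k$. Any limit value coincides with $c_VT_+^s$ on $\CC^k$, where that current already has mass $c_V$. So the limit value has no mass on $L_\infty$, and the convergence holds on all of $\PP^k$.
\end{proof}

\end{document}
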